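\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\title{Homogeneous spaces, cotangent bundles and complete Calabi-Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\el}{\mathfrak{l}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

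\begin{document}
\maketitle
\begin{abstract}
Let $M=G/K$ be a compact homogeneous space with finite fundamental group. We prove that if B\"ohm's simplicial complex of $M$ is not contractible, then $T^*M$ has a complete invariant Ricci-flat K\"ahler metric, with Euclidean volume growth, whose K\"ahler form is the canonical symplectic form. This applies to symmetric spaces of compact type of every rank, to quotients by maximal connected subgroups, and to the Aloff-Wallach spaces.
\end{abstract}
\centerline{\small\textbf{MSC classification}: 53C25; 32Q25, 32U05, 53C30}
\centerline{\small\textbf{Keywords}: Cotangent bundle, homogeneous space, Calabi-Yau, symplectic cone.}

\section*{Introduction}
A cotangent bundle is a symplectic cone away from its zero section, and one can ask whether its symplectic form is the K\"ahler form of a Calabi-Yau metric. Conti \cite{Conti} used invariant forms to construct Calabi-Yau metrics with conical K\"ahler form on a neighbourhood of the sphere bundle in $T\CP^2$. Here we look for metrics that are defined on the whole bundle and complete, over a general homogeneous base.

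Let $G$ be a compact connected Lie group and $K$ a closed subgroup, such that $M=G/K$ has dimension $n>0$ and finite fundamental group. Suppose that $T\subset G$ is a torus centralizing $K$, and that $\h=\kk+\mathfrak t$ is its own normalizer in $\g$. When $K$ is connected this is no restriction: take a maximal torus of the centralizer of $K$. The set
\[\LL=\{\el\mid \h\subsetneq\el\subsetneq\g,\ \el\text{ an $\Ad K$-invariant subalgebra}\}\]
is finite, and its chains are the simplices of a simplicial complex $\Sigma$ (see \cite{Bohm,BohmKerr}). The empty complex counts as non-contractible. B\"ohm proved, for connected $K$, that $M$ has an invariant Einstein metric if $\Sigma$ is not contractible. In Theorem~\ref{thm:main} we draw a different conclusion from the same hypothesis:
\begin{quote}\itshape
If $\Sigma$ is not contractible, then $T^*M$ has a complete $G$-invariant Ricci-flat K\"ahler metric with Euclidean volume growth, whose K\"ahler form is the canonical symplectic form. The underlying complex manifold is $X=G^\C/K^\C$.
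\end{quote}

Complete invariant Ricci-flat K\"ahler metrics on $X$ were known for symmetric spaces of rank one \cite{Calabi,Stenzel}, and, from hyperk\"ahler geometry, for Hermitian symmetric spaces and complex flag manifolds \cite{BG,Kronheimer,Biquard}. Symmetric spaces of rank two were settled by Biquard and Delcroix \cite{BD}, who raised the question of higher rank, and by Nghiem \cite{Nghiem}. In arbitrary rank, Bielawski \cite{Bielawski} solved the relevant real Monge-Amp\`ere equation, without addressing completeness. Most recently, Liu \cite{Liu} has constructed complete Calabi-Yau metrics on smooth affine varieties with torsion canonical bundle that degenerate, by a negative valuation, to a given Ricci-flat K\"ahler cone. To apply that theorem to $X$, one would first have to find the cone and its metric. Our proof uses no model at infinity. It covers symmetric spaces of every rank, and also spaces for which the equation has no known reduction to a real one.

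\medskip
We obtain the metric as a rescaled limit of Cheng-Yau metrics on large domains. This idea is due to Kan \cite{Kan}, who carried it out in rank one by ODE methods. In general, three further ingredients are needed. A gradient estimate for the potential passes to the limit and gives completeness. A count of polynomials prevents collapsing. Finally, the sublevel sets of the potential can only degenerate along subalgebras, and the topology of $\Sigma$ allows us to choose domains for which they do not.

The first section illustrates the method on $\CP^m$. The second describes invariant pseudoconvex sets. The third and fourth contain the estimates on Cheng-Yau metrics, which are combined into a compactness result in Section~\ref{sec:compact}. In the last section we prove the theorem, give examples, and discuss the contractible case, which we do not settle.

\section{The cotangent bundle of $\CP^m$}
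This section serves as motivation, and is not used in the proofs.

The manifold $X$ carries a $G^\C$-invariant holomorphic $n$-form, defined up to sign; let $\nu$ be the associated real volume form. A strictly plurisubharmonic solution of
\begin{equation}\label{eqn:MA}
(\ddb u)^n=\kappa\, e^{\eps u}\,\nu,\qquad \kappa>0,\ \eps\geq0,
\end{equation}
is the potential of a K\"ahler metric $g$ with $\Ric=-\eps g$.

For $M=\CP^m$, an invariant function depends on one radial variable $t$. Up to a constant, \eqref{eqn:MA} reads
\[u''(u')^{n-1}=\kappa\, e^{\eps u}\sinh^{n-1}t\,\cosh t\]
(see \cite{Stenzel,Kan}). For $\eps=0$ and $\kappa=1$ it is solved by $u=\cosh t-1$, which gives Calabi's metric. The function $|\nabla u|^2$ is a constant multiple of $(u')^2/u''\leq 2u$. Thus $\sqrt u$ is proper and Lipschitz, and the metric is complete. We shall see that an inequality of this kind holds in general.

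For $m=2$, the K\"ahler forms in \cite{Conti} are the cones over the contact forms $\eta_1+B\eta_2+C\eta_3$, where the $\eta_a$ define the $3$-Sasaki structure of the sphere bundle and $\eta_2$ is the tautological form. The Reeb flows rotate each of these forms into a multiple of $\eta_2$. So each of these cones is symplectomorphic to the complement of the zero section in $T^*\CP^2$, and our problem is the global version of the one considered there.

A new difficulty appears on $\CP^m\times\CP^m$, where $a\,u(t_1)+a^{-1}u(t_2)$ is a solution for every $a>0$. As $a$ tends to $0$ or $\infty$, the sublevel sets become infinitely long in the direction of one factor. These two degenerations are the two points of $\Sigma$. A path joining them must pass through sublevel sets that are not elongated; Lemma~\ref{lemma:topology} generalizes this observation.

\section{Invariant pseudoconvex sets}\label{sec:convex}
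The group $G\times T$ acts on $M$ by $(g,t)\cdot xK=gxt^{-1}K$. We replace $G$ with this group, and divide by the intersection of the isotropy group with the connected centre. This changes neither $X$ nor $\LL$. From now on, therefore,
\[\h=\kk\oplus\z,\qquad H=K\times Z\subset G,\]
where $Z$ is the connected centre of $G$. Fix an invariant scalar product on $\g$, and set $\p=\h^\perp$. By hypothesis no non-zero vector of $\p$ commutes with $\kk$, and $\g=[\g,\g]+\kk$ because $\pi_1(M)$ is finite. In particular $\dim\p\geq2$. Every subalgebra $\el\supset\h$ is its own normalizer; if $\Ad K$-invariant, it is the Lie algebra of the compact group $L=K\exp\el$.

Let $\pi\colon G^\C\to S=G\backslash G^\C$ be the projection. Then $S$ is a Hadamard manifold, on which $G^\C$ acts isometrically on the right, with geodesics $t\mapsto\pi(\exp(itv)g)$, $v\in\g$. We write
\[E(v)=\pi(\exp iv),\quad o=E(0),\quad S_\el=E(\el),\quad x+\tau=x\exp(i\tau)\quad(\tau\in\z).\]
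We identify $G$-invariant sets and functions on $X$ with $K^\C$-invariant ones on $S$, and also denote by $o$ the base point of $X$. A function on $S$ is called plurisubharmonic (psh) if its lift to $G^\C$ is. A continuous psh function is convex, since on $z\mapsto\exp(zv)g$ it is subharmonic and depends only on $\operatorname{Im}z$.

By orthogonal projection to $S_\h$, every point of $S$ can be written as
\begin{equation}\label{eqn:polar}
x=(E(v)+\tau)k,\qquad v\in\p,\ \tau\in\z,\ k\in K^\C.
\end{equation}
Here $|v|=\dist(x,S_\h)$, and $\tau$ is a smooth function of $x$. The points fixed by $K$ have $v=0$. The $K$-orbit of $E(v)+\tau$ has centre of mass $o+\tau$. Hence a closed convex $K^\C$-invariant set that contains $x$ also contains $o+\tau$.

By a \emph{disc} we mean a continuous map from the closed unit disc to $S$ which lifts, over the interior, to a holomorphic map into $G^\C$. The next lemma is well known; compare \cite{Donaldson}.
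\begin{lemma}\label{lemma:discs}
The distance between two discs is subharmonic. Every continuous loop in $S$ bounds a unique disc.
\end{lemma}
\begin{proof}
We have $d(\pi a,\pi b)=|ab^{-1}|$, where $|g|=d(o,\pi g)$. Moreover $|g|=\sup_\lambda|\lambda|^{-1}\log\|\rho_\lambda(g)\|$, where $\rho_\lambda$ runs over the irreducible unitary representations of $G$ with highest weight $\lambda\neq0$. So $|g|$ is psh, which proves the first claim and uniqueness.

A smooth loop $\exp iv(\theta)$ factors as $\gamma_u\gamma_+$, where $\gamma_u$ is a loop in $G$ and $\gamma_+$ extends holomorphically to the unit disc \cite[Ch.~8]{PS}. This gives existence for smooth loops. The general case follows by uniform approximation, using the first claim and Montel's theorem.
\end{proof}

We call $A\subset S$ \emph{pseudoconvex} if it is non-empty, closed and convex, and contains every disc whose boundary it contains.
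\begin{lemma}\label{lemma:dist}
A non-empty closed convex set $A$ is pseudoconvex if and only if $\dist(\cdot,A)$ is psh.
\end{lemma}
\begin{proof}
Sufficiency is the maximum principle. Conversely, given a disc $\gamma$, let $\gamma'$ be the disc bounded by the nearest-point projection of its boundary to $A$. Then $\gamma'$ lies in $A$. So $\dist(\gamma(0),A)\leq d(\gamma(0),\gamma'(0))$, and this is at most the boundary average of $\dist(\gamma,A)$.
\end{proof}
If $A$ is pseudoconvex, so is the closure of $A+\z$, by Kiselman's minimum principle \cite{Kiselman}. We write $A_j\to A$ if the distance functions converge locally uniformly. By Lemma~\ref{lemma:dist}, a sequence of pseudoconvex sets containing $o$ subconverges to a pseudoconvex set. Notice that
\begin{equation}\label{eqn:interior}
\text{a compact subset of the interior of $A$ lies in $A_j$ for large $j$.}
\end{equation}
Indeed, moving a point outside $A_j$ a length $a$ directly away from its projection gives a point at distance at least $a$ from $A_j$.

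\begin{lemma}\label{lemma:span}
Let $A$ be pseudoconvex and $K^\C$-invariant. There are $\tau\in\z$ and an $\Ad K$-invariant subalgebra $\mathfrak s\supset\kk$ such that $A-\tau$ is contained in $S_{\mathfrak s}$ and is a neighbourhood of $o$ there.
\end{lemma}
\begin{proof}
By \cite[\S1]{CG}, $A$ is the closure of a convex totally geodesic submanifold $A^\circ$, and at each point of $A\setminus A^\circ$ the directions pointing into $A^\circ$ lie in an open half-space. Take $E(v)+\tau\in A^\circ$ with $v\in\p$. The directions from $o+\tau$ to the $K$-orbit of this point average to zero, so $o+\tau\in A^\circ$. Translating, assume $\tau=0$. Then $\mathfrak s=T_oA^\circ$ is an invariant subspace containing $\kk$, and $A\subset E(\mathfrak s)$.

For $v,w\in\mathfrak s$ and small $a>0$, consider the disc
\[\zeta\mapsto\pi\exp\bigl(a\zeta(v+iw)+\tfrac i2a^2[v,w]\bigr).\]
For small $P,Q\in\g$, the Campbell-Hausdorff formula gives $\pi\exp(P+iQ)=E(Q-\frac12[P,Q])$ up to terms of third order. So the boundary of our disc is within $O(a^3)$ of the loop $E(a\sin\theta\,v+a\cos\theta\,w)$, which lies in $A$. By Lemma~\ref{lemma:dist}, its centre $E(\frac12a^2[v,w])$ is within $O(a^3)$ of $A$. Hence $[v,w]\in\mathfrak s$.
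\end{proof}

\begin{lemma}\label{lemma:thick}
There is $c>0$ with the following property. If $A$ is pseudoconvex and $K^\C$-invariant, and $E(v)\in A+\z$ for all unit vectors $v\in\p$, then $A$ contains a ball $B(o+\tau,c)$ with $\tau\in\z$.
\end{lemma}
\begin{proof}
Let $v_1,\dots,v_m$ be an orthonormal basis of $\p$, and choose $\tau_a$ with $E(v_a)+\tau_a\in A$. Then $A$ contains the convex hull of the points $o+\tau_a$. Joining $E(v_a)+\tau_a$ to the barycentre of the $o+\tau_b$, $b\neq a$, we find $E(v_a/m)+\bar\tau\in A$, where $\bar\tau=\frac1m\sum\tau_b$.

Hence $A-\bar\tau$ contains the smallest $K^\C$-invariant pseudoconvex set $A_0$ containing $o$ and the $E(v_a/m)$. This set does not depend on $A$. The subalgebra $\mathfrak s$ attached to it by Lemma~\ref{lemma:span} contains $\kk+\p$, so $\mathfrak s+\z=\g$. Therefore $\mathfrak s\supset[\g,\g]+\kk=\g$, and $A_0$ contains a ball centred in $o+\z$.
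\end{proof}

\begin{proposition}\label{prop:structure}
Let $A$ be pseudoconvex and $H^\C$-invariant. Let $\el=\el(A)$ be the subalgebra generated by the $v\in\g$ such that the ray $E(tv)$, $t\geq0$, lies in $A$. Then $A$ is $L^\C$-invariant, contains $S_\el$, and lies within bounded distance of $S_\el$.
\end{proposition}
\begin{proof}
Clearly $o\in A$, and $\el$ is $\Ad K$-invariant and contains $\h$. Suppose $S_\el\not\subset A$. For $x\in A\cap S_\el$, let $\varrho(x)<\infty$ be the radius of the largest ball of $S_\el$ centred at $x$ and contained in $A$. The function
\[(g,z)\mapsto\max_{v\in\el,\ |v|\leq1}\dist\bigl(\pi(\exp(zv)g),A\bigr)\]
is psh on $L^\C\times\C$ and depends only on $(\pi g,\operatorname{Im}z)$. So it is convex on $S_\el\times\R$, and its zero set $\{(x,t)\mid x\in A,\ |t|\leq\varrho(x)\}$ is convex. Thus $\varrho$ is concave. Its non-empty superlevel sets are pseudoconvex in $S_\el$, and hence in $S$, by Lemma~\ref{lemma:discs} applied to both spaces.

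These sets are $H^\C$-invariant, so they contain $o$, and $\varrho$ is maximal at $o$. Being concave and non-negative, $\varrho$ is then constant on every ray from $o$ in $A$. So $\{\varrho=\varrho(o)\}$ contains all these rays, and by Lemma~\ref{lemma:span} it is a neighbourhood of $o$ in $S_\el$. Then $A$ contains a ball of $S_\el$ about $o$ of radius larger than $\varrho(o)$, which is absurd. Hence $S_\el\subset A$.

For $x\in A$ and $v\in\el$, the subharmonic function $z\mapsto\dist(x\exp(zv),A)$ on $\C$ is bounded by $d(x,o)$. It is therefore zero, and $A$ is $L^\C$-invariant. If $\dist(\cdot,S_\el)$ were unbounded on $A$, invariance would give arbitrarily long segments in $A$ orthogonal to $S_\el$ at $o$. In the limit we would get a ray orthogonal to $\el$.
\end{proof}

For an $H^\C$-invariant convex set $A\ni o$ and $\el\in\LL\cup\{\g\}$, set
\begin{gather*}
r_\el(A)=\sup\{r\mid E(v)\in A\text{ for all }v\in\el\cap\p,\ |v|\leq r\},\\
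R(A)=\sup_{x\in A}\dist(x,S_\h).
\end{gather*}
\begin{corollary}\label{cor:radii}
For $r\geq1$ and $t>0$ there are constants $\rho(r)$ and $R_*(r,t)$ such that every $H^\C$-invariant pseudoconvex set $A$ with $1\leq r_\g(A)\leq r$ satisfies:
\begin{enumerate}
\item[(i)] the $\el\in\LL$ with $r_\el(A)>\rho(r)$ do not generate $\g$;
\item[(ii)] if $R(A)>R_*(r,t)$, then $r_\el(A)>t$ for some $\el\in\LL$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $A_j\to A$ be a convergent sequence of such sets. By \eqref{eqn:interior} we have $A\neq S$, so $\el(A)\neq\g$. If $r_\el(A_j)\to\infty$, then $\el\subset\el(A)$. As $\LL$ is finite, this gives (i).

If $R(A_j)\to\infty$, then $A$ contains a ray with direction in $\p$, so $\el(A)\in\LL$. Since $o$ is interior to $A$, by Proposition~\ref{prop:structure} so is all of $S_{\el(A)}$. By \eqref{eqn:interior}, $r_{\el(A)}(A_j)\to\infty$, which gives (ii).
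\end{proof}

\section{K\"ahler-Einstein potentials}
Let $\sigma$ be a smooth, $G$-invariant, strictly psh exhaustion of $X$ with $\sigma(o)<1$. By convexity, $\Omega=\{\sigma<1\}$ has smooth boundary. We use the following result, in which the constant bounds the error made by the function $-(n+1)\log(1-\sigma)$ in the equation.
\begin{theorem}[\cite{CY80}]\label{thm:CY}
There is a unique smooth strictly psh function $\varphi$ on $\Omega$ such that $\ddb\varphi$ is complete and
\[(\ddb\varphi)^n=e^\varphi\nu,\qquad|\varphi+(n+1)\log(1-\sigma)|\leq C.\]
The constant $C$ is uniform under $C^2$-small changes of $\sigma$ near $\overline\Omega$.
\end{theorem}
We set $\varphi=+\infty$ outside $\Omega$. By uniqueness $\varphi$ is $G$-invariant, and by the maximum principle its non-empty sublevel sets are pseudoconvex. It attains its minimum at some $o+\tau$, and it is strictly convex on the geodesics through this point with direction in $\p\oplus\z$. By \eqref{eqn:polar}, its minimum set is a single $G$-orbit in $X$.

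\begin{lemma}\label{lemma:continuity}
If $\sigma$ varies continuously in $C^\infty$, in a locally uniformly proper family, then $\varphi\in(-\infty,+\infty]$ is jointly continuous in the point and the parameter.
\end{lemma}
\begin{proof}
The function $w_a=\varphi+a(\varphi-\min\varphi)+n\log(1+a)$ is a supersolution for $a>0$ and a subsolution for $-1<a<0$. Fix a small $a>0$, and then a large $t$. If $\sigma'$ is close enough to $\sigma$, Theorem~\ref{thm:CY} gives $w_{-a}\leq\varphi'\leq w_a$ on $\{\varphi=t\}$. By the maximum principle, the same holds on $\{\varphi\leq t\}$. This proves continuity at points of $\Omega$. At the other points it follows from the bound in Theorem~\ref{thm:CY}.
\end{proof}

For any $\eps>0$, the function
\begin{equation}\label{eqn:u}
u=(\varphi-\min\varphi)/\eps\geq0
\end{equation}
solves \eqref{eqn:MA} with $\kappa=\eps^{-n}e^{\min\varphi}$. Let $g$ be its K\"ahler metric. We recall the gradient estimate of \cite{CY75}: on a complete manifold with $\Ric\geq-\eps$, a positive harmonic function $f$ on $B(x,r)$ satisfies
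\begin{equation}\label{eqn:harmonic}
|\nabla f|(x)\leq C(r^{-1}+\sqrt\eps)f(x),
\end{equation}
where $C$ depends only on the dimension.
\begin{lemma}\label{lemma:gradient}
We have $|\nabla u|_g\leq C(\sqrt u+\sqrt\eps\,u)$, where $C$ depends only on $n$.
\end{lemma}
\begin{proof}
Since $u$ is the potential of $g$, its Laplacian is a positive dimensional constant $2a$. So $u+a(r^2-t^2)$ is harmonic on $\Omega\times\R$, and positive for $|t|<r$. If $u(x)>0$, apply \eqref{eqn:harmonic} at $(x,0)$ with $r=\sqrt{u(x)}$. If $u(x)=0$, the gradient vanishes at $x$.
\end{proof}

The next lemma is a version of Ahlfors' argument. For a holomorphic map $f$ from a neighbourhood of the closed unit ball of $\C^n$ to $\Omega$, let $J_f$ be the density of $f^*\nu$.
\begin{lemma}\label{lemma:Schwarz}
We have $\kappa J_f(0)\leq C\sup_{|z|\leq1}e^{(1-\eps)u(f(z))}$, where $C$ depends only on $n$. In particular, $e^{\min\varphi}J_f(0)\leq C$.
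\end{lemma}
\begin{proof}
We may assume $J_f(0)>0$. The function $e^{u\circ f}J_f(1-|z|^2)^{n+1}$ has an interior maximum, near which $\log J_f$ is pluriharmonic. At that point
\[0\leq\ddb(u\circ f)\leq-(n+1)\ddb\log(1-|z|^2).\]
Taking determinants gives $\kappa e^{\eps u\circ f}J_f(1-|z|^2)^{n+1}\leq C$ there. Now compare the maximum with the value at $0$. The last claim is the case $\eps=1$.
\end{proof}

\section{A volume estimate}
We now show that a K\"ahler manifold with many slowly growing holomorphic functions cannot be collapsed. The use of Gram determinants to select a good scale comes from \cite{CM,Li}, and the pointwise bound is in the spirit of \cite{Berman}. See \cite{Wang} for a related dimension estimate.
\begin{lemma}\label{lemma:volume}
Let $Y$ be a complete connected K\"ahler manifold of complex dimension $n$ with $\Ric\geq-1$. Let $p\in Y$, $a,N>0$ and $0<r\leq1/(16N+40)$. Suppose that for each large $k$ there is a space $V_k$ of holomorphic functions, of finite dimension $d_k\geq ak^n$, such that
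\[\sup_Y|f|\leq r^{-Nk}\sup_{B(p,r)}|f|,\qquad f\in V_k.\]
Then $\vol B(p,t)\geq c\,t^{2n}$ for all $t\leq r$, where $c>0$ depends only on $n$, $a$, $N$.
\end{lemma}
\begin{proof}
Set $w=d(p,\cdot)^2$. For $r^{-1}\leq\beta\leq r^{-2}$, give $V_k$ the norm
\[\|f\|_\beta^2=\int_{B(p,1)}|f|^2e^{-k\beta w}.\]
Let $\Gamma(\beta)$ be the logarithm of the Gram determinant of a fixed basis. Let $b_\beta=\sum|f_j|^2e^{-k\beta w}$, where $(f_j)$ is an orthonormal basis. Integrating over $B(p,1)$, we have
\[\int b_\beta=d_k,\qquad \Gamma'(\beta)=-k\int w\,b_\beta.\]
By the hypothesis and the mean value inequality,
\[\|f\|^2_{r^{-1}}\leq C'r^{-2Nk}\int_{B(p,2r)}|f|^2\leq C'r^{-2Nk}e^{4k}\|f\|^2_{r^{-2}},\]
where $C'$ depends on $Y$, $p$ and $r$, but not on $k$. So, for large $k$,
\[\Gamma(r^{-1})-\Gamma(r^{-2})\leq(2N+5)k\,d_k\log(1/r).\]
Hence $\beta\int w\,b_\beta\leq(2N+5)d_k$ for some $\beta$. Set $s=\sqrt{(4N+10)/\beta}$, so that $r\leq s\leq\frac12$. By Chebyshev's inequality,
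\begin{equation}\label{eqn:half}
\int_{B(p,s)}b_\beta\geq d_k/2.
\end{equation}

On the other hand, $\log|f|^2$ is subharmonic, and $\Delta w\leq C(n)$ weakly on $B(p,1)$ by Laplacian comparison. So $y=|f|^2e^{-k\beta w}$ satisfies $\Delta y\geq-C(n)k\beta\,y$ weakly. For large $k$, the balls of radius $(k\beta)^{-1/2}$ centred in $B(p,\frac12)$ are $2$-bi-Lipschitz to Euclidean balls. Moser's local estimate on these balls gives $y\leq C(n)(k\beta)^n\|f\|_\beta^2$ on $B(p,\frac12)$.

Taking the supremum over unit vectors $f$, we obtain $b_\beta\leq C(n)(k\beta)^n$ there. With \eqref{eqn:half}, this yields $\vol B(p,s)\geq c\,s^{2n}$. The Bishop-Gromov inequality completes the proof.
\end{proof}

\section{Compactness}\label{sec:compact}
We first introduce a family of domains. Let $F$ be a closed equivariant algebraic embedding of the affine variety $X$ in a unitary $G$-module. Adding a constant coordinate, we assume $q=|F|^2\geq1$. Likewise, for $\el\in\LL\cup\{\h\}$, let $F_\el$ be the pullback to $X$ of such an embedding of $G^\C/L^\C$, and $q_\el=|F_\el|^2$.

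A point $s\in\Sigma$ has barycentric coordinates $s_\el$, supported on a chain; let $\el_s$ be the smallest element of this chain. For small $\eta>0$ and $0<\delta\leq1$, we set
\[\sigma=\eta\Bigl((1-\delta)\sum_\el s_\el q_\el+\delta q\Bigr),\qquad\Omega=\{\sigma<1\},\qquad\ell=\log\frac1{\eta\delta}.\]
For $\delta=1$ the parameter $s$ plays no role, and this is the only case we allow when $\Sigma$ is empty. The constants $c,C>0$ below do not depend on $(\eta,\delta,s)$.

The function $\log q$ is convex on $S$ and proper on $X$, so it grows at least linearly in $|v|+|\tau|$, in the notation of \eqref{eqn:polar}. Hence
\begin{equation}\label{eqn:outer}
|v|+|\tau|\leq C\ell\quad\text{on }\Omega.
\end{equation}
Moreover $\log q$ is Lipschitz on $S$, and the $q_\el$ that occur in $\sigma$ are invariant under $\exp(i\el_s)$. So, for all sufficiently small $\eta$,
\begin{equation}\label{eqn:inner}
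\sigma\leq\tfrac12\ \text{ on }B(E(v),2)\subset S,\qquad\text{if }v\in\el_s\cap\p,\ |v|\leq c\ell.
\end{equation}
When $\delta=1$, this holds with $\p$ in place of $\el_s\cap\p$.

Let $\varphi$ be the potential of $\Omega$, and consider the $H^\C$-invariant pseudoconvex sets
\[A_t=\{\varphi\leq\min\varphi+t\}+\z,\qquad t>0.\]
On each ray from the origin of $\p$, the function $v\mapsto\min_\tau\varphi(E(v)+\tau)$ is convex and increases strictly from $\min\varphi$ until it reaches $+\infty$. By Lemma~\ref{lemma:continuity}, each $r_\el(A_t)$ is continuous in $(t,\eta,\delta,s)$ and strictly increasing in $t$. By \eqref{eqn:inner}, there is then a unique $\eps=\eps(\eta,\delta,s)$, continuous in the parameters, such that
\[r_\g(A_\eps)=1.\]
We use this $\eps$ to define $u$ by \eqref{eqn:u}.

\begin{proposition}\label{prop:compact}
Consider a sequence of parameters along which $\ell\to\infty$ and $R(A_\eps)\leq R_0$. After translating by elements of $\z$ and passing to a subsequence, every compact subset of $X$ eventually lies in $\Omega$, and the functions $u$ converge smoothly to a $G$-invariant exhaustion $u_\infty\geq0$ of $X$. The form $\ddb u_\infty$ defines a complete K\"ahler metric with Euclidean volume growth, and
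\[(\ddb u_\infty)^n=\kappa_\infty\nu,\qquad|\nabla u_\infty|\leq C\sqrt{u_\infty},\]
for a constant $\kappa_\infty>0$.
\end{proposition}
\begin{proof}
We omit the index of the sequence. The constants may now depend on $R_0$.

\smallskip\noindent\emph{Step 1: $\eps\leq e^{-c\ell}$ for large $\ell$.}
Take $v$ as in \eqref{eqn:inner} with $|v|=c\ell$. Let $\xi_1,\dots,\xi_n$ be a unitary basis of the orthogonal complement of $\Ad(\exp iv)\kk^\C$ in $\g^\C$. By \eqref{eqn:inner}, $f(z)=\exp(\sum z_a\xi_a)\exp(iv)\cdot o$ maps the closed unit ball into $\Omega$. As $\Ad$ has determinant one, $J_f(0)$ is a fixed multiple of $|\Ad(\exp iv)\alpha|^2$, where $\alpha\in\Lambda^{\dim\kk}\g$ is a unit generator of $\Lambda^{\dim\kk}\kk$.

For a unit vector $v'\in\p$, the function $t\mapsto\log|\Ad(\exp itv')\alpha|^2$ is even and convex. It is positive for $t\neq0$, because $v'$ does not normalize $\kk$. By compactness it is at least $ct$ for $t\geq1$. Lemma~\ref{lemma:Schwarz} now gives
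\begin{equation}\label{eqn:min}
e^{\min\varphi}\leq Ce^{-c\ell}.
\end{equation}

For a lower bound, consider the components $\tau_a$ of the function $\tau$ in \eqref{eqn:polar}. In a local trivialization of the principal $Z^\C$-bundle $X\to G^\C/H^\C$, the function $\tau$ is the imaginary part of a logarithmic fibre coordinate plus a function on the base. So the $\ddb\tau_a$ are pulled back from the base, and $\ddb q_\h+\sum i\partial\tau_a\wedge\bar\partial\tau_a$ is positive and $Z^\C$-invariant. By \eqref{eqn:outer}, for large $\ell$ the function $w=q_\h+\ell^{-2}|\tau|^2$ satisfies
\[0\leq w\leq C_1,\qquad\ddb w>0,\qquad(\ddb w)^n\geq c\,\ell^{-2n}\nu\]
on $\Omega\cap\{|v|\leq R_0\}$.

Let $\eps'=\min(\eps,1)$. On $\{\varphi\leq\min\varphi+\eps'\}$, the function $\varphi-\eps'w/2C_1$ has an interior minimum. Comparing complex Hessians at that point gives $e^{\min\varphi+1}\geq c(\eps')^n\ell^{-2n}$. The claim follows from \eqref{eqn:min}.

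\smallskip\noindent\emph{Step 2: a lower bound on volumes.}
By Lemma~\ref{lemma:thick}, after a translation $0\leq u\leq1$ on a fixed ball $B(o,c_0)\subset S$. For an orthonormal basis $(\xi_a)$ of $\g$, viewed as vector fields on $X$, the invariant function $\sum|\xi_a|_g^2$ is a constant multiple of the Laplacian of $u$ on $S$. Integrating against a cutoff function, we find a point $x_0\in X$, corresponding to a point of $B(o,c_0/2)$, where this function is at most $C$. So the orbit $Gx_0$ has $g$-diameter at most $C$.

Let $V_k$ be the space of polynomials of degree at most $k$ in the components of $F$; then $\dim V_k\geq ck^n$. For $f\in V_k$, $g_0\in G$ and $\xi\in\g$, the function $z\mapsto f(g_0\exp(z\xi)x_0)$ has exponential type at most $Ck|\xi|$. On the real axis it is bounded by $\sup_{Gx_0}|f|$. By \eqref{eqn:outer}, every point of $\Omega$ has the form $g_0\exp(i\xi)x_0$ with $|\xi|\leq C\ell$. The Phragm\'en-Lindel\"of principle and Step 1 give
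\[\sup_\Omega|f|\leq e^{Ck\ell}\sup_{Gx_0}|f|\leq\eps^{-Nk/4}\sup_{Gx_0}|f|\]
for a fixed $N$. So Lemma~\ref{lemma:volume} applies to $(\Omega,\eps g)$, with $p=x_0$ and $r=\eps^{1/4}$. Rescaling,
\begin{equation}\label{eqn:volume}
\vol_gB_g(x_0,t)\geq c\,t^{2n},\qquad t\leq\eps^{-1/4}.
\end{equation}

\smallskip\noindent\emph{Step 3: $c\leq\kappa\leq C$, and $\{u\leq2\}$ lies in a fixed compact subset of $X$.}
Let $P=\{\tau\in\z\mid u(o+\tau)\leq2\}$, and let $|P|$ be its volume, with $|P|=1$ if $\z=0$. The set $P$ is convex and contains the ball of radius $c_0$. Since $u$ is convex and vanishes at a point of $o+\z$, we have
\begin{equation}\label{eqn:box}
\{u\leq2\}\subset\{|v|\leq2R_0,\ \tau\in P\}.
\end{equation}
By Lemma~\ref{lemma:gradient}, $\{u\leq2\}$ contains $B_g(x_0,c)$. Thus \eqref{eqn:MA}, \eqref{eqn:volume} and \eqref{eqn:box} give $\kappa|P|\geq c$.

Conversely, by John's theorem $\frac12P$ contains an ellipsoid $\tau_0+\Lambda(\text{unit ball})$ with $|\det\Lambda|\geq c|P|$. Taking midpoints shows that $u\leq2$ on $B(o+\tau,c_0/2)$ for every $\tau\in\frac12P$. Hence, for an orthonormal basis $(v_a)$ of $\p$, the map
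\[f(z',z'')=\exp\Bigl(\frac{c_0}2\sum z'_av_a\Bigr)\exp(i\tau_0+\Lambda z'')\cdot o\]
sends the unit ball of $\C^{\dim\p}\times\z^\C$ into $\{u\leq2\}$. As $J_f(0)\geq c|P|^2$, Lemma~\ref{lemma:Schwarz} gives $\kappa|P|^2\leq C$.

The two inequalities, together with $|P|\geq c$, bound $|P|$, $\kappa$ and $1/\kappa$. A convex set of bounded volume containing a fixed ball is uniformly bounded, so the claim follows from \eqref{eqn:box}.

\smallskip\noindent\emph{Step 4: convergence.}
By Step 3 and convexity, for each $t$ the set $\{u\leq t\}$ lies in a fixed compact subset of $X$. By Lemma~\ref{lemma:gradient}, $\log(1+u)$ is uniformly Lipschitz for $g$. So the components of $F$, which are harmonic, are bounded by $C(t)$ on the unit $g$-balls centred in $\{u\leq t\}$. By \eqref{eqn:harmonic}, $\ddb q\leq C(t)\,\ddb u$ on $\{u\leq t\}$. Equation \eqref{eqn:MA} then gives
\[C(t)^{-1}\ddb q\leq\ddb u\leq C(t)\,\ddb q\quad\text{on }\{u\leq t\}.\]

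In particular, for each $t$ the functions $\min(u,t)$ are uniformly Lipschitz for a fixed metric. Along a subsequence, $\kappa\to\kappa_\infty>0$ and $u$ converges to a continuous function $u_\infty\colon X\to[0,\infty]$ with compact sublevel sets. The set $D=\{u_\infty<\infty\}$ is open, and convex in $S$. On $D$ the convergence is smooth, by the complex Evans-Krylov estimate \cite{Blocki} and Schauder theory.

Equation \eqref{eqn:MA} and Lemma~\ref{lemma:gradient} pass to the limit with $\eps=0$. Thus $\sqrt{u_\infty}$ is proper and Lipschitz on $D$, and the limit metric is complete and Ricci-flat. Each ball $B_g(x_0,t)$ stays in a fixed compact subset of $D$, so \eqref{eqn:volume} gives Euclidean volume growth.

\smallskip\noindent\emph{Step 5: $D=X$.}
The closure $A$ of $D$ in $S$ is pseudoconvex, being the limit of the sublevel sets of $u_\infty$. Apply Proposition~\ref{prop:structure} to the closure of $A+\z$, obtaining a subalgebra $\el$. If $\el\neq\g$, then $F_\el$ is a bounded non-constant holomorphic map on $D$, which contradicts \eqref{eqn:harmonic}. So $A+\z$ is dense in $S$.

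It suffices to prove $o+\z\subset A$. Indeed, for $x\in A$ the convex function $\tau\mapsto\dist(x+\tau,A)$ is then bounded, hence zero. So $A=S$, and $D=X$ by \eqref{eqn:interior}.

Suppose instead that $o+\z\not\subset A$. Then there is a non-zero $e\in\h$, orthogonal to $\kk$, such that $\langle e,\tau\rangle\leq C$ whenever $o+\tau\in A$. The vector $e$ is fixed by $K$, as it is determined by its pairing with $\z$. Let $G_e$ be its centralizer, and $Q=G_e^\C U$ the parabolic subgroup defined by $e$ or by $-e$, with unipotent radical $U$. By the Iwasawa decomposition, we can define a function on $S$ by
\[\psi(E(v)\,\gamma)=\langle e,v\rangle,\qquad v\in\g_e,\ \gamma\in U.\]
Under $Q$ it changes by a pluriharmonic character that vanishes on $K^\C$, so $\psi$ is a function on $X$. We choose the sign for which $\ddb\psi$ is the pullback of a K\"ahler form on $G^\C/Q$, namely a multiple of the Kirillov-Kostant form. (For integral $e$, $\psi$ is the logarithm of the norm on the orbit of a highest weight vector.)

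We claim that $\psi\leq C$ on $A$. Let $x=E(v)\gamma\in A$. The curve
\[\zeta\mapsto E(v)\exp(\zeta e)\,\gamma\exp(-\zeta e)\]
has a holomorphic lift. For real $\zeta$ it equals $x\exp(-\zeta e)$, and so lies in $A$. On one half-plane it is bounded and tends to $E(v)$ as $|\operatorname{Im}\zeta|\to\infty$. By Lemma~\ref{lemma:dist} and the maximum principle, $E(v)\in A$. Now $\psi$ is $K$-invariant and affine on $S_{\g_e}$, so it takes the value $\psi(x)$ at the centre of mass of the $K$-orbit of $E(v)$. This centre lies in $A$ and is fixed by $K$, so it has the form $(o+\tau)k$. Hence $\psi(x)=\langle e,\tau\rangle\leq C$.

Locally, $e^{m\psi}$ is the pullback under a holomorphic map of the K\"ahler potential $|t|^2e^{m\chi(z)}$, where $t\in\C^*$ and $\chi$ is a local potential on $G^\C/Q$. This potential defines a K\"ahler cone. Its curvature vanishes in the $t$ direction. On horizontal vectors it is a positive multiple of the curvature of $m\,\ddb\chi$ minus a tensor of fixed positive constant holomorphic sectional curvature. So for large $m$ the bisectional curvature of the cone is non-positive.

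The Chern-Lu inequality \cite{Yau} now shows that the positive function $a=\Delta e^{m\psi}$ satisfies $\Delta\log a\geq0$ on $D$. As $e^{m\psi}$ is bounded, $y=a\exp(e^{m\psi})$ satisfies $\Delta\log y\geq cy$, and so $\Delta y\geq cy^2$. On a complete manifold with Ricci curvature bounded below this inequality has no positive solution \cite{CY75}, a contradiction.
\end{proof}

\section{Calabi-Yau structures on $T^*M$}
\subsection{Existence}
It remains to find a sequence to which Proposition~\ref{prop:compact} applies, and to identify the symplectic form of the limit.
\begin{lemma}\label{lemma:topology}
Suppose that $\Sigma$ is not contractible. There is $R_0$ such that, for every small $\eta$, some choice of $(\delta,s)$ gives $R(A_\eps)\leq R_0$.
\end{lemma}
\begin{proof}
In the notation of Corollary~\ref{cor:radii}, let $\rho_1=\rho(1)$ and $R_0=R_*(1,\rho_1+1)$. If $\LL$ is empty, the statement follows from part (ii). Otherwise, fix $\eta$ and suppose that $R(A_\eps)>R_0$ for all $(\delta,s)$.

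Let $A$ be an $H^\C$-invariant pseudoconvex set, and let $r$, $\rho$ satisfy
\begin{equation}\label{eqn:admissible}
1\leq r_\g(A)\leq r,\qquad\rho\geq\rho(r),\qquad\max_{\el\in\LL}r_\el(A)>\rho+1.
\end{equation}
For $\rho\leq a\leq\rho+1$, the $\el\in\LL$ with $r_\el(A)>a$ generate an element $\el^a(A)$ of $\LL$, which decreases as $a$ increases. Regarding these elements as vertices of $\Sigma$, we obtain a point
\[\Phi_\rho(A)=\int_\rho^{\rho+1}\el^a(A)\,da\in\Sigma.\]
It depends continuously on $\rho$ and on the numbers $r_\el(A)$.

By our assumption, $\Phi_{\rho_1}(A_\eps)$ is defined for all $(\delta,s)$. It is independent of $s$ when $\delta=1$. So for every $\delta$ the map
\begin{equation}\label{eqn:selfmap}
\Sigma\to\Sigma,\qquad s\mapsto\Phi_{\rho_1}(A_\eps),
\end{equation}
is null-homotopic. We show that for small $\delta$ it is homotopic to the identity.

If $\delta\leq\frac12$, then $\Omega+\z$ lies in one of the sets $\{q_\el\leq2|\LL|/\eta\}$. So $r_\g(\Omega+\z)\leq r$, with $r$ depending only on $\eta$. It follows that $R(A_\eps)\to\infty$ as $\delta\to0$, uniformly in $s$: otherwise Proposition~\ref{prop:compact} would give a sequence with $r_\g(\Omega+\z)\to\infty$. Let $\rho_2=\max(\rho_1,\rho(r))$. Fix $\delta$ so small that, for all $s$,
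\[R(A_\eps)>R_*(1,\rho_2+1),\qquad c\ell>\rho_2+1,\]
where $c$ is the constant in \eqref{eqn:inner}. Choose $t_*$ so large that $t_*\geq\eps$ and $A_{t_*}\supset\{\sigma\leq\frac12\}$ for all $s$.

Now deform \eqref{eqn:selfmap} through the maps $s\mapsto\Phi_\rho(A_t)$, first raising $\rho$ from $\rho_1$ to $\rho_2$, and then raising $t$ from $\eps$ to $t_*$. Condition \eqref{eqn:admissible} holds throughout, with $1$ in place of $r$ in the first stage. By \eqref{eqn:inner} we have $r_{\el_s}(A_{t_*})>\rho_2+1$. So every vertex in the support of $\Phi_{\rho_2}(A_{t_*})$ contains $\el_s$.

To a simplex with smallest vertex $\el$, assign the subcomplex spanned by the elements of $\LL$ containing $\el$. This subcomplex is a cone, and the assignment preserves inclusions. Both the final map and the identity send each simplex into its subcomplex. They are therefore homotopic, by the carrier lemma \cite[Lemma~10.1]{Bjorner}. Thus $\Sigma$ is contractible, a contradiction.
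\end{proof}

\begin{lemma}\label{lemma:symplectic}
Let $u_\infty$ be as in Proposition~\ref{prop:compact}. Then $(X,\ddb u_\infty)$ is equivariantly symplectomorphic to $(T^*M,d\lambda)$, where $\lambda$ is the tautological form.
\end{lemma}
\begin{proof}
As for $\varphi$, convexity shows that the critical set of $u_\infty$ is a single orbit, and after a translation it is $M=G\cdot o$. Let $\theta=\frac i2(\bar\partial-\partial)u_\infty$, and define $\mu\colon X\to\g^*$ by $\mu(\xi)=\theta(\xi)$. Since $G^\C$ is transitive, $\mu$ vanishes exactly on $M$. The form $\theta$ also vanishes there, so $M$ is Lagrangian.

The Liouville field $W$ of $\theta$ is a positive constant multiple of $\nabla u_\infty$. It is complete by the gradient bound, and $W\mu=\mu$ because $\theta$ is invariant. Every point outside $M$ flows to a fixed compact regular level of $u_\infty$. It follows that $\mu$ is proper.

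The equivariant Weinstein theorem identifies a neighbourhood of $M$ with a neighbourhood of the zero section in $T^*M$. There $\theta-\lambda=df$, with $f$ invariant. Replace $\theta$ with $\theta-d(\chi f)$, where $\chi$ is an invariant cutoff function equal to $1$ near $M$. This does not change $\mu$. The new Liouville field $W'$ satisfies $W'\mu=\mu$, so it is complete, and its backward flow brings each point arbitrarily close to $M$. The Euler field of $T^*M$ has the same properties, and the two fields agree where $|\mu|$ is small. Their flows extend the identification to a global symplectomorphism.
\end{proof}

\begin{theorem}\label{thm:main}
Let $M=G/K$ have finite fundamental group, with $G$ compact and connected. Let $T\subset G$ be a torus centralizing $K$ such that $\kk+\mathfrak t$ is its own normalizer, and suppose that $\Sigma$ is not contractible.

Then $T^*M$ has a complete $G$-invariant Ricci-flat K\"ahler metric with Euclidean volume growth, whose K\"ahler form is $d\lambda$ and whose underlying complex manifold is $G^\C/K^\C$. If $M$ is orientable, there is a parallel holomorphic volume form, for which the zero section is special Lagrangian.
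\end{theorem}
\begin{proof}
Let $\eta\to0$, and choose $(\delta,s)$ by Lemma~\ref{lemma:topology}. Then $\ell\to\infty$, and Proposition~\ref{prop:compact} and Lemma~\ref{lemma:symplectic} give the metric.

If $M$ is orientable, an invariant volume form on $M$ extends to a $G^\C$-invariant holomorphic $n$-form on $X$. It is real on $M$. By the Monge-Amp\`ere equation it has constant norm, and so it is parallel.
\end{proof}

\subsection{Examples}
\begin{corollary}
The conclusion of Theorem~\ref{thm:main} holds in each of the following cases.
\begin{enumerate}
\item $M$ is a symmetric space of compact type, of any rank. In particular, every connected complex semisimple Lie group has a complete Calabi-Yau metric with Euclidean volume growth, bi-invariant under a maximal compact subgroup.
\item $\pi_1(M)$ is finite and $\kk$ is a maximal subalgebra of $\g$, for instance because $\kk$ acts irreducibly on $\g/\kk$.
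\item $K$ is connected and $[\h,\h]\subset\kk\subset\h$, where $\h\subset\g$ is one of
\[\mathfrak s\Bigl(\bigoplus_a\mathfrak u(n_a)\Bigr)\subset\mathfrak{su}(N),\quad\bigoplus_a\mathfrak{sp}(n_a)\subset\mathfrak{sp}(N),\quad\bigoplus_a\mathfrak{so}(n_a)\subset\mathfrak{so}(N).\]
Here $N=n_1+\dots+n_m$, $m\geq2$, and all $n_a\geq3$ in the last case. This includes all the Aloff-Wallach spaces.
\end{enumerate}
\end{corollary}
\begin{proof}
In the first two cases we take $T$ trivial. If a symmetric space has $m$ irreducible factors, $\LL$ is the set of non-empty proper subsets of the factors, and $\Sigma$ is a sphere of dimension $m-2$. In the second case, $\kk$ is not an ideal because $\pi_1(M)$ is finite; so it is its own normalizer, and $\Sigma$ is empty.

In the third case, let $\mathfrak t$ be the centre of $\h$. The off-diagonal blocks $\p_{ab}$ are irreducible and pairwise inequivalent, and $[\p_{ab},\p_{bc}]=\p_{ac}$ for distinct indices. So $\LL$ is the proper part of the lattice of partitions of $\{1,\dots,m\}$. The reduced Euler characteristic of $\Sigma$ is the M\"obius number of this lattice, which is $(-1)^{m-1}(m-1)!\neq0$.
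\end{proof}
Further spaces with non-contractible $\Sigma$ can be found in \cite{Bohm,BohmKerr}.

\begin{remark}
One would like the theorem to hold for every compact homogeneous space with finite fundamental group. We have neither proved nor disproved this. The condition on $\Sigma$ is used only in Lemma~\ref{lemma:topology}, and it is not necessary: for $\CP^{2m+1}=\mathrm{Sp}(m+1)/\mathrm{Sp}(m)\mathrm U(1)$ the complex is a point, and Calabi's metric is invariant. On the other hand, some spaces with contractible $\Sigma$ have no invariant Einstein metric \cite{WZ}, so the analogous statement in B\"ohm's setting is false.
\end{remark}
\begin{remark}
Unlike the constructions of \cite{BD,Nghiem,Liu}, ours does not identify the tangent cone at infinity. Nor is the metric unique in general, as the rank two examples of \cite{BD,Nghiem} show.
\end{remark}

\end{document}
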